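\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\A}{\mathfrak A}
\newcommand{\F}{\mathcal F}
\newcommand{\ba}{\mathbf a}
\newcommand{\bb}{\mathbf b}

\title{Exponential growth rates of cluster algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that a mutation-infinite cluster algebra of rank $n$ grows as $c(n-1)^N$, whether or not it is skew-symmetrizable, and that all other exponential growth rates lie between two absolute constants greater than one. Growth is purely exponential for closed surfaces and orbifolds and for extended affine types, but not for a torus with a hole. On the way we prove that every finitely generated acylindrically hyperbolic group has purely exponential growth.
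\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

This paper sharpens the classification of cluster algebras by growth obtained in~\cite{FSTT}.

Fomin and Zelevinsky~\cite{FZ1} attach a cluster algebra $\A$ of rank $n$ to every totally sign-skew-symmetric integer $n\times n$ matrix $B$. This class contains all skew-symmetrizable matrices and all acyclic sign-skew-symmetric ones~\cite{HL}. The seeds of $\A$ are the vertices of an $n$-regular graph, the \emph{exchange graph}, whose edges are mutations. Let $\gamma(N)$ be the number of seeds within $N$ mutations of the initial one. We call
$$\lambda=\limsup_{N\to\infty}\gamma(N)^{1/N}$$
the \emph{growth rate} of $\A$. We write $f\lesssim g$ if $f(N)\le Cg(N)$ for some $C$ and all large $N$, and $f\asymp g$ if $f\lesssim g\lesssim f$. The growth is \emph{purely exponential} if $\lambda>1$ and $\gamma(N)\asymp\lambda^N$.

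Fomin, Shapiro and Thurston~\cite{FST} determined which cluster algebras from surfaces grow polynomially. Orbifolds were treated in~\cite{FST3}. Felikson, Shapiro, Thomas and Tumarkin~\cite{FSTT} then listed all skew-symmetrizable cluster algebras of polynomial growth, and proved that $\lambda>1$ for the others. Their methods give no further information on $\lambda$ or on $\gamma(N)/\lambda^N$.

Two special cases are better understood. Warkentin~\cite{W} found a full $(n-1)$-ary tree in the exchange graph of every connected mutation-infinite quiver, and the skew-symmetric case of part (1) below follows at once from this. For surfaces, an upper bound on $\lambda$ that does not depend on the surface is due to Sleator, Tarjan and Thurston~\cite{STT} and to Rafi and Tao~\cite{RT}.

Our main result is the following.

\begin{theorem}\label{main}
Let $\A$ be a cluster algebra of rank $n\ge3$ whose exchange matrix $B$ is totally sign-skew-symmetric and has a connected diagram. Assume that $\A$ is not one of the algebras of polynomial growth listed in~\cite[Theorem~1.1]{FSTT}.
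\begin{enumerate}
\item If $B$ is mutation-infinite, then $\gamma(N)\sim c\,(n-1)^N$ for some $c>0$. This case includes every $B$ that is not skew-symmetrizable.
\item If $B$ is mutation-finite, then $\lambda_0\le\lambda<9$, where $\lambda_0>1$ is an absolute constant attained in rank at most $10$. If $n\ge4$, then also $\lambda<n-1$.
\item If $B$ is mutation-finite and not of type $X_6$ or $X_7$, then one of the following holds:
\begin{enumerate}
\item $\A$ is of exceptional type, or comes from a surface or orbifold without boundary, and $\gamma(N)\asymp\lambda^N$;
\item $\A$ comes from a surface or orbifold with $h\ge1$ holes, and
$$\lambda^N\lesssim\gamma(N)\lesssim N^h\lambda^N.$$
\end{enumerate}
\item If $\A$ comes from an unpunctured torus with one hole, then $\gamma(N)\asymp N\lambda^N$, where $\lambda=1.6956\dots$ is the real root of $\lambda^3=\lambda^2+2$.
\end{enumerate}
\end{theorem}

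Thus cluster algebras have uniformly exponential growth, and in rank at least $4$ the growth rate detects finite mutation type. One might hope that exponential growth is always purely exponential. Part (4) disproves this in every rank $n\ge4$, and shows that (3b) is sharp for $h=1$.

Part (3) rests on a statement about groups.

\begin{theorem}\label{groups}
Let an acylindrically hyperbolic group act on a connected locally finite graph with finite vertex stabilizers and finitely many orbits of vertices. Then the graph has purely exponential growth. In particular, a finitely generated acylindrically hyperbolic group has purely exponential growth with respect to every finite generating set.
\end{theorem}

This was proved by Coornaert~\cite{C} for hyperbolic groups, and by Yang~\cite{Y} in the presence of a strongly contracting element. Ding and Yang~\cite{DY} recently obtained the upper bound $\lambda^{N+o(N)}$ for acylindrically hyperbolic groups with an effective error term, and the bound $N^d\lambda^N$, for some $d$, for mapping class groups of closed surfaces. They asked whether mapping class groups have purely exponential growth. Theorem~\ref{groups} answers this question affirmatively.

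\begin{remark}
Three things are left open. We do not determine the exact order of $\gamma(N)/\lambda^N$ in case (3b), except as in (4). For $X_6$ and $X_7$ we prove only (2) and the bound $\gamma(N)\gtrsim\lambda^N$. Finally, we reduce $\lambda_0$ to an explicit finite list of algebras but do not compute it.
\end{remark}

The proof is organized as follows. Section~\ref{prelim} fixes notation. In Section~\ref{infinite} we introduce a version of Warkentin's forks that needs no symmetrizer, and prove (1). In Section~\ref{finite} we prove (2), mainly by cutting surfaces along arcs. Section~\ref{pure} contains the proofs of Theorem~\ref{groups} and of (3). Part (4) is a computation on the Farey tessellation, carried out in Section~\ref{torus}. Coefficients are ignored until Section~\ref{coeff}.

\section{Exchange matrices and exchange graphs}\label{prelim}

\subsection{Diagrams and mutations}
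An integer matrix $B=(b_{ij})$ is \emph{sign-skew-symmetric} if for all $i,j$ either $b_{ij}=b_{ji}=0$ or $b_{ij}b_{ji}<0$. Put
$$a_{ij}=|b_{ij}|,\qquad w_{ij}=a_{ij}a_{ji},\qquad \|B\|=\sum_{i,j}a_{ij}.$$
The \emph{diagram} of $B$ has an arrow $i\to j$ of \emph{weight} $w_{ij}$ whenever $b_{ij}>0$. The mutation $B'=\mu_k(B)$ negates row and column $k$, and for each path $p\to k\to q$ it sets
$$b'_{pq}=b_{pq}+a_{pk}a_{kq},\qquad b'_{qp}=b_{qp}-a_{qk}a_{kp}.$$
The other entries do not change. Mutation preserves connectedness of the diagram. It commutes with $B\mapsto-B$, with $B\mapsto -B^T$, and with restriction to a set of vertices containing $k$.

All our matrices are \emph{totally} sign-skew-symmetric, that is, they stay sign-skew-symmetric under every sequence of mutations. Seeds are taken up to permutation of indices. The $n$ neighbors of a seed are distinct, since they omit different variables of its cluster.

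In a connected graph of bounded degree we have $\gamma(N+1)\asymp\gamma(N)$. Hence $\lambda$ and the $\asymp$-class of $\gamma$ do not depend on the base vertex. We denote by $\sigma(N)$ the number of vertices at distance exactly $N$ from it.

\begin{lemma}\label{fekete}
If a connected locally finite graph has finitely many orbits of vertices under its automorphism group, then $\gamma(N)\gtrsim\lambda^N$.
\end{lemma}

\begin{proof}
The largest size $\gamma^*(N)$ of a ball of radius $N$ is submultiplicative, and $\gamma^*\asymp\gamma$. By Fekete's lemma, $\gamma^*(N)\ge\lambda^N$.
\end{proof}

The lemma applies to every mutation-finite algebra, because its mapping class group (or cluster modular group) acts on the exchange graph with finite stabilizers and finitely many orbits.

\subsection{Surfaces and orbifolds}
As in~\cite{FSTT}, a \emph{feature} is a hole, a puncture or an orbifold point. We use the following classification.

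\begin{theorem}[\cite{FST,FT,FST1,FST2,FST3,FSTT}]\label{known}
Let $B$ be a connected mutation-finite skew-symmetrizable matrix of size at least $3$. All weights in its mutation class are at most $4$. The growth is exponential in the following two cases, and polynomial otherwise.
\begin{enumerate}
\item $B$ comes from a surface or orbifold $S$ of genus $g$ with $f$ features, where $g\ge1$ or $f\ge4$. The exchange graph is then a component of the flip graph of tagged triangulations of $S$.
\item $B$ is of type $X_6$ or $X_7$, or of one of the extended affine types $E_6^{(1,1)}$, $E_7^{(1,1)}$, $E_8^{(1,1)}$, $G_2^{(*,+)}$, $G_2^{(*,*)}$, $F_4^{(*,+)}$, $F_4^{(*,*)}$. These exceptional types have ranks between $4$ and $10$.
\end{enumerate}
\end{theorem}

Let $\F(S)$ be the flip graph of ordinary ideal triangulations of $S$. A pending arc, that is, an arc ending at an orbifold point, is regarded as one side of one triangle, folded in half.

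Passing from a tagged triangulation to the associated ideal one~\cite[Section~9]{FST} maps the exchange graph onto $\F(S)$. This map sends edges to edges, paths lift, and fibers have at most $2^p$ elements, where $p$ is the number of punctures. So the two growth functions are equivalent under $\asymp$, and we work with $\F(S)$.

\section{Growth of mutation-infinite cluster algebras}\label{infinite}

\subsection{Forks}
Forks of quivers, together with the quiver versions of Lemmas~\ref{step} and~\ref{exist}, are due to Warkentin~\cite{W}. His definition compares the sizes of individual entries. We use instead inequalities that are invariant under conjugation by positive diagonal matrices.

\begin{definition}
A matrix is a \emph{weak fork with return $r$} if
\begin{itemize}
\item[(F1)] some arrow enters $r$ and some arrow leaves $r$;
\item[(F2)] after removal of $r$ the diagram is acyclic, and any two of its vertices are joined by an arrow of weight greater than $4$;
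\item[(F3)] whenever $i\to r\to j$, we have $j\to i$, $\ 2a_{ij}>a_{ir}a_{rj}$ and $2a_{ji}>a_{jr}a_{ri}$.
\end{itemize}
It is a \emph{fork} if also $w_{ri}>4$ for all $i\ne r$.
\end{definition}

Every vertex of a fork lies on an oriented triangle.

\begin{lemma}\label{step}
Let $B$ be a weak fork with return $r$, and let $w_{rk}>4$. Suppose that every $x\neq r$ with $w_{rx}\le4$ satisfies $r\to k\to x$ or $x\to k\to r$. Then $B'=\mu_k(B)$ is a fork with return $k$. If $B$ is a fork, then $\|\mu_k(B)\|>\|B\|>\|\mu_r(B)\|$.
\end{lemma}

\begin{proof}
Replacing $B$ by $-B$, we may assume $r\to k$. There is an arrow $i\to r$, and (F3) gives $k\to i$. So (F1) holds for $k$.

We claim that for each path $p\to k\to q$ in $B$ we have $p\to q$ in $B'$, and
\begin{equation}\label{grow}
a'_{pq}>\max(a_{pq},\tfrac12a_{pk}a_{kq}),\qquad
a'_{qp}>\max(a_{qp},\tfrac12a_{qk}a_{kp}).
\end{equation}
This is clear if $b_{pq}\ge0$. Otherwise $p,k,q$ form an oriented triangle, and (F2) forces $p=r$. Applying (F3) to $q\to r\to k$, we get
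$$a_{rk}a_{kq}>\tfrac12w_{rk}a_{rq}>2a_{rq},\qquad
a_{qk}a_{kr}>\tfrac12w_{rk}a_{qr}>2a_{qr}.$$
The claim follows from the mutation rule.

The claim gives (F3) for $k$ in $B'$. It also gives $w'_{pq}>w_{pk}w_{kq}/4>4$. Every pair of weight at most $4$ in $B$ is one of these pairs $\{p,q\}$, so all weights of $B'$ exceed $4$.

Arrows between vertices other than $r,k$ keep their directions. Each arrow $i\to r$ is reversed, because $r\to k\to i$. Hence $r$ is a source of $B'$ once $k$ is removed, and (F2) holds for $k$.

Finally, \eqref{grow} gives $\|B'\|>\|B\|$. By (F3), $\mu_r$ strictly decreases each $a_{ij}$ that it changes, and by (F1) it changes at least one.
\end{proof}

\subsection{Existence of forks}
Let $p,q$ be joined by an arrow of weight $w$, and let $x$ be a third vertex. Let $(k_t)_{t\in\Z}$ alternate between $p$ and $q$, and put $B_0=B$, $B_{t+1}=\mu_{k_t}(B_t)$. Replacing $B$ by $-B$ if necessary, we have $k_t\to k_{t+1}$ in $B_t$ for all $t$.

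Put $c_t=a_{k_tk_{t+1}}$, and let $y_t$ be the $(x,k_t)$ entry of $B_t$. The $(x,k_{t+1})$ entry of $B_t$ is then $-y_{t-1}$. With $z_t=\sqrt{c_t}\,y_t$, the mutation rule gives
\begin{equation}\label{rec}
y_{t+1}+y_{t-1}=c_t\max(y_t,0),\qquad z_{t+1}+z_{t-1}=\sqrt w\,\max(z_t,0).
\end{equation}

\begin{lemma}\label{three}
If $w>4$ and $x$ is adjacent to $p$ or $q$, then for all large $t$ the restriction of $B_t$ to $\{p,q,x\}$ is a fork with return $k_{t-1}$.
\end{lemma}

\begin{proof}
Two consecutive $z_t$ cannot both vanish, since the restricted diagram stays connected. So \eqref{rec} shows that $z_t>0$ for arbitrarily large $t$.

If every positive $z_t$ with $t\ge1$ were smaller than $z_{t-1}$, then $y_0>y_2>\cdots$ would be an infinite decreasing sequence of positive integers. Hence some $z_t$ is positive and at least $z_{t-1}$. From then on $z_{t+1}\ge(\sqrt w-1)z_t$, so $z_t$ increases to infinity.

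For large $t$, put $r=k_{t-1}$ and $i=k_t$. In $B_t$ we have $i\to r\to x\to i$ and
$$2a_{xi}=2y_t>y_t+y_{t-2}=c_{t-1}y_{t-1}=a_{xr}a_{ri}.$$
The same argument for $-B^T$ gives the other inequality in (F3). Both weights at $x$ tend to infinity.
\end{proof}

\begin{lemma}\label{exist}
If $B$ is connected, $n\ge3$, and some weight in the mutation class of $B$ exceeds $4$, then this class contains a fork.
\end{lemma}

\begin{proof}
Suppose first that $w_{pq}>4$ and that every other vertex is adjacent to $p$ or $q$. Call a proper set $C$ of vertices a \emph{core} if there is $r\in C$ with the following two properties:
\begin{itemize}
\item for each $x\notin C$, the restriction to $C\cup\{x\}$ is a fork with return $r$;
\item the directions of the arrows between $x$ and $C$ do not depend on $x$.
\end{itemize}
By Lemma~\ref{three}, $\{p,q\}$ becomes a core after enough mutations. A matrix with a core of size $n-1$ is a fork, so it suffices to enlarge a smaller core $C$.

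Write $C=C^-\sqcup C^+$, where $C^-\to x\to C^+$ for all $x\notin C$. Both parts are nonempty. Choose $u\notin C$ and put $B'=\mu_u(B)$. By Lemma~\ref{step}, $B'$ is a fork with return $u$ on $C\cup\{u\}$. In $B'$ we have $C^+\to u\to C^-$, and therefore $C^-\to C^+$.

Let $x\notin C\cup\{u\}$. Since $x$ and $u$ are attached to $C$ in the same way, $\mu_u$ cancels nothing between $x$ and $C$. More precisely, if $x\to u$ in $B$, then for $c\in C^+$
$$a'_{xc}=a_{xc}+a_{xu}a_{uc},\qquad a'_{cx}=a_{cx}+a_{cu}a_{ux}.$$
If $u\to x$, the same formulas hold for $c\in C^-$. The remaining entries between $x$ and $C$ are unchanged. Hence $C^-\to x\to C^+$ in $B'$, and $B'$ is a weak fork with return $u$ on $C\cup\{u,x\}$. Its only weight that can be at most $4$ is $w_{ux}$.

Fix $k\in C^-$, so that $u\to k\to x$ in $B'$. By Lemma~\ref{step}, $\mu_k(B')$ is a fork with return $k$ on $C\cup\{u,x\}$. In this fork $u\to x\to k$, and the other arrows between $x$ and $C$ are directed as in $B'$. So $C\cup\{u\}$ is a core of $\mu_k(B')$.

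In the general case, choose a matrix in the class and a set $F$ of vertices, with $|F|\ge2$ as large as possible, such that $w_{ij}>4$ for all distinct $i,j\in F$. If $F$ missed a vertex, some $v\notin F$ would be adjacent to some $p\in F$. The first part, applied to $F\cup\{v\}$ with any $q\in F\setminus\{p\}$, would then contradict maximality. So $F$ contains all vertices, and the first part applies.
\end{proof}

\subsection{Matrices that are not skew-symmetrizable}
A cycle $i_1,\dots,i_m$ of the diagram, oriented or not, is \emph{balanced} if
$$a_{i_1i_2}a_{i_2i_3}\cdots a_{i_mi_1}=a_{i_2i_1}a_{i_3i_2}\cdots a_{i_1i_m}.$$
The matrix is skew-symmetrizable if and only if all cycles are balanced~\cite[Lemma~7.4]{FZ2}. The next lemma extends \cite[Proposition~7.2]{FZ2}, where the weights are at most $3$.

\begin{lemma}\label{sym}
If all weights in the mutation class of $B$ are at most $4$, then $B$ is skew-symmetrizable.
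\end{lemma}

\begin{proof}
Suppose not, and take a shortest unbalanced cycle among all matrices in the class. It has no chords, since a chord splits it into two shorter cycles, one of which is unbalanced.

Suppose its length is at least $4$. After a mutation at a source of the cycle if necessary, it contains a path $i\to k\to j$. Mutation at $k$ creates entries $a'_{ij}=a_{ik}a_{kj}$ and $a'_{ji}=a_{jk}a_{ki}$. This gives a shorter unbalanced cycle, which is impossible.

So we may assume that $B$ is an unbalanced triangle. A $3\times3$ matrix is an unbalanced triangle exactly when its determinant $b_{12}b_{23}b_{31}+b_{13}b_{21}b_{32}$ is nonzero. The mutation rule preserves this expression, so all matrices in the class of $B$ are unbalanced triangles.

None of them is acyclic. Indeed, if $1\to2\to3$ and $1\to3$, then $\mu_2$ produces the weight
\begin{equation}\label{acyc}
(a_{13}+a_{12}a_{23})(a_{31}+a_{32}a_{21}).
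\end{equation}
This exceeds $4$ unless all six entries equal $1$, in which case the triangle is balanced.

Hence in \eqref{rec} we have $z_t>0$ for all $t\in\Z$, and $z_{t+1}+z_{t-1}=\sqrt w\,z_t\le2z_t$. A positive concave sequence on $\Z$ is constant. It follows that $w=4$ and $y_{t+1}=y_{t-1}$, so $2a_{xq}=a_{xp}a_{pq}$. This holds for every ordering $x,p,q$ of the vertices. Therefore $a_{12}a_{23}a_{31}=8=a_{13}a_{32}a_{21}$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}(1)]
If $B$ is mutation-infinite, some weight in its class exceeds $4$. By Lemma~\ref{sym}, the same is true if $B$ is not skew-symmetrizable. In both cases Lemma~\ref{exist} gives a seed whose matrix is a fork, say at distance $D$ from the initial seed.

By Lemma~\ref{step}, a fork has $n-1$ neighbors of larger norm, which we call its children. They are forks, and each has exactly one neighbor of smaller norm. So no seed is a child of two forks, and our fork has $(n-1)^j$ distinct descendants in generation $j$. In particular, $B$ is mutation-infinite and $\gamma(N)\ge(n-1)^{N-D}$ for $N\ge D$.

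On the other hand, $\sigma(N+1)\le(n-1)\sigma(N)$ for $N\ge1$. Thus $\sigma(N)/(n-1)^N$ decreases to a limit $c'$. Summing, we get $\gamma(N)/(n-1)^N\to c'(n-1)/(n-2)$, and the lower bound shows that $c'>0$.
\end{proof}

\section{Growth rates of mutation-finite cluster algebras}\label{finite}

From now on $B$ is mutation-finite, and hence skew-symmetrizable.

\begin{lemma}\label{strict}
If $n\ge4$, then $\lambda<n-1$.
\end{lemma}

\begin{proof}
Every seed has a pair of vertices with $w_{ij}\le3$. Otherwise all weights equal $4$, any four vertices contain an acyclic triangle, and \eqref{acyc} exceeds $4$. Alternating mutations at such a pair trace a cycle of length $4$, $5$, $6$ or $8$ in the exchange graph~\cite{FZ1}.

Let $v$ be a seed at distance $N\ge1$ from the initial one, with a neighbor $v^-$ at distance $N-1$. Consider the $(n-1)^8$ non-backtracking paths of length $8$ from $v$ whose first step avoids $v^-$. Suppose they ended at distinct seeds at distance $N+8$. Then they would form an embedded tree containing all edges at its vertices of depths $1,\dots,7$. No cycle of length at most $8$ could pass through a vertex of depth $4$, a contradiction. Hence $\sigma(N+8)\le((n-1)^8-1)\sigma(N)$.
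\end{proof}

The next lemma is an instance of the encoding method of~\cite{STT}; see also~\cite{RT}. We include the proof to cover orbifolds.

\begin{lemma}\label{eight}
The growth rate of $\F(S)$ is at most $8$.
\end{lemma}

\begin{proof}
Let $t$ be the number of triangles in a triangulation, and consider a shortest sequence of $N$ flips starting at the base vertex. Mark each triangle that occurs by the side whose flip destroys it. Leave it blank if it survives to the end.

Call an arc \emph{ready} if it is the marked side of every triangle adjacent to it. The arc that is flipped next is always ready. The flip of any ready arc can be moved to the front of the remaining sequence, since the flips before it do not touch its triangles. So, after fixing an order on the arcs of each triangulation, we may assume that the first ready arc is always flipped. The sequence is then determined by the initial marks and by the marks on the one or two triangles created at each step.

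Two new triangles cannot both be marked by their common new arc, since the sequence is shortest. So a step that creates no blank triangle has at most $8$ options. At most $t$ steps create a blank triangle, and each has at most $7$ options. Hence $\sigma(N)\le4^t(N+1)^t8^N$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}(2)]
The upper bounds follow from Theorem~\ref{known} and the last two lemmas.

For the lower bound, let $S$ satisfy $g\ge1$ or $f\ge4$. If $S'$ is obtained by cutting $S$ along an arc, possibly discarding a triangle, then $\F(S')$ is a subgraph of $\F(S)$. So the growth rate of $\F(S')$ is at most that of $\F(S)$. Apply the following cuts for as long as possible.
\begin{itemize}
\item If a hole carries at least two marked points, cut off a triangle containing two consecutive boundary segments.
\item If $f\ge5$, or if $g\ge1$ and $f\ge2$, cut along an arc joining two different features. This replaces $(g,f)$ by $(g,f-1)$.
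\item If $g\ge2$ and $f=1$, cut along a nonseparating loop. This replaces $(g,1)$ by $(g-1,2)$.
\end{itemize}
Each cut lowers the rank and preserves the condition that $g\ge1$ or $f\ge4$. We end with $(g,f)=(0,4)$ or $(1,1)$, and with one marked point on each hole. There are finitely many such surfaces and orbifolds. Their ranks are at most $10$, and they grow exponentially by Theorem~\ref{known}.

Let $\lambda_0$ be the least growth rate among these and the exceptional algebras of Theorem~\ref{known}(2). Then $\lambda\ge\lambda_0>1$.
\end{proof}

Our finite list contains the once-punctured torus, which has rank $3$. So $\lambda_0\le2$, and $\lambda_0$ is a lower bound in the mutation-infinite case as well.

\section{Cluster algebras of purely exponential growth}\label{pure}

\subsection{Acylindrically hyperbolic groups}
An isometric action is \emph{acylindrical} if for each $R$ there are $L$ and $M$ such that, given two points at distance at least $L$, at most $M$ group elements move both by at most $R$. A group is \emph{acylindrically hyperbolic} if it acts acylindrically on a hyperbolic space with two independent loxodromic elements~\cite{O}. A \emph{quasi-tree} is a geodesic space quasi-isometric to a tree. We use two results.
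\begin{itemize}
\item (Balasubramanya~\cite{B}) An acylindrically hyperbolic group has a possibly infinite generating set whose Cayley graph is a quasi-tree. The action on this graph is acylindrical and has two independent loxodromic elements.
\item (Kerr~\cite{K}) A quasi-tree admits a map to a simplicial tree that changes distances by at most an additive constant.
\end{itemize}

The idea of the proof is to find, inside a ball, a free basis of a semigroup whose size is a fixed proportion of the ball. Inserting fixed separators between group elements is standard, see~\cite{Y}. Discarding some elements to make the products distinct is the method of forbidden words of Fujiwara and Sela~\cite{FS}, which Fujiwara~\cite{Fu} extended to acylindrical actions. Here the elements to keep are found as the leaves of a finite tree.

\begin{proof}[Proof of Theorem~\ref{groups}]
Let $G$ be the group and $o$ the base vertex of the graph. Let $|g|$ be the distance from $o$ to $go$, and put $\beta(N)=\#\{g\in G:|g|\le N\}$. Then $|gg'|\le|g|+|g'|$ and $\beta\asymp\gamma$. Since $G$ contains a nonabelian free semigroup, $\lambda>1$. By Lemma~\ref{fekete}, it remains to prove $\beta(N)\lesssim\lambda^N$.

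\smallskip
\emph{Step 1: constants.}
Let $d$ be the left-invariant metric on $G$ given by the quasi-tree. Write
$$(x|y)_z=\tfrac12\bigl(d(x,z)+d(y,z)-d(x,y)\bigr),\qquad (x|y)=(x|y)_1 .$$
Choose a map $\phi$ from $G$ to the vertices of a simplicial tree $T$ that changes distances by at most $C$. Root $T$ at $\phi(1)$. The map $\phi$ changes Gromov products by at most $3C/2$. So with $\delta=3C$ we have
\begin{equation}\label{hyp}
(x|y)_z\ge\min\bigl((x|x')_z,(x'|y)_z\bigr)-\delta .
\end{equation}

Taking powers of two independent loxodromic elements, we find $K$ with the following property. For every $L$ there are $\ba,\bb\in G$ with $d(1,\ba),d(1,\bb)\ge L$ such that
\begin{equation}\label{schottky}
(x|y)\le K-\delta\quad\text{for all distinct }x,y\in\{\ba^{\pm1},\bb^{\pm1}\}.
\end{equation}
Fix an integer $D\ge K+2\delta+2C$. A quantity is called \emph{bounded} if it is bounded in terms of $C$ and $D$ alone. We take $L>10D$, and large enough for the use of acylindricity in Step 4.

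\smallskip
\emph{Step 2: a large semigroup.}
A \emph{chain} is a sequence $(g_1,\dots,g_k)$ in $G$ with $d(1,g_i)\ge L$ and $(g_i^{-1}|g_{i+1})\le K$. Its partial products $x_i=g_1\cdots g_i$ satisfy
\begin{equation}\label{chain}
d(1,x_k)\ge L,\qquad (1|x_k)_{x_i}\le K+2\delta\quad(0\le i\le k).
\end{equation}
We recall the standard argument. If $(1|x_i)_{x_{i-1}}\le K+\delta$, then $(1|x_{i-1})_{x_i}\ge L-K-\delta$, and \eqref{hyp} gives $(1|x_{i+1})_{x_i}\le K+\delta$. So this bound holds for all $i$, and $d(1,x_i)$ increases with $i$. Reading the chain backwards gives $(x_{i+1}|x_k)_{x_i}\ge L-K-\delta$. One more use of \eqref{hyp} proves \eqref{chain}.

Let $P$ be the set of products of chains that begin and end with $\ba$, and let $P_N=\{u\in P:|u|\le N\}$. By \eqref{schottky}, $P$ is a semigroup. Moreover, $u\ba$ and $u\bb\ba$ lie in $P$ whenever $u$ does.

Fix $t\in G$ with $d(1,t)\ge2L$. For any $g\in G$, some $g'\in\{g,gt\}$ satisfies $d(1,g')\ge L$. By \eqref{hyp} and \eqref{schottky}, any element of $G$ has Gromov product greater than $K$ with at most one of $\ba^{\pm1},\bb^{\pm1}$. So there are $s,s'\in\{\ba,\bb\}$ such that $(\ba,s,g',s',\ba)$ is a chain. Its product determines $g$ up to $8$ choices. Hence, for some constant $c_1$,
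\begin{equation}\label{large}
\beta(N)\le8\,\#P_{N+c_1}.
\end{equation}

\emph{Step 3: branching.}
For $u\in P$, let $v(u)$ be the ancestor of $\phi(u)$ at distance $D$ from it. It exists because $d(1,u)\ge L$. If $u'\in P\cup\{1\}$, then by \eqref{chain} the vertex $\phi(u)$ lies within $D$ of the segment from the root to $\phi(uu')$. Therefore
\begin{equation}\label{anc}
v(u)\ \text{ is an ancestor of }\ \phi(uu').
\end{equation}

Let $m(u)$ be the last common ancestor of $\phi(u\ba)$ and $\phi(u\bb\ba)$. By \eqref{chain}, both $(1|u\ba)_u$ and $(1|u\bb\ba)_u$ are at most $K+2\delta$. Also $(\bb|\bb\ba)\ge L-K$, so \eqref{hyp} and \eqref{schottky} give $(u\ba|u\bb\ba)_u=(\ba|\bb\ba)\le K$. Thus $\phi(u)$ is within $D$ of all three sides of the tripod spanned by the root, $\phi(u\ba)$ and $\phi(u\bb\ba)$. It is therefore within $D$ of the center $m(u)$ of this tripod.

It follows that $\phi(u\ba)$ and $\phi(u\bb\ba)$ are at distance at least $L-C-D>D$ from $m(u)$. So $v(u\ba)$ and $v(u\bb\ba)$ lie in two different branches below $m(u)$.

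\smallskip
\emph{Step 4: the map $m$ has uniformly finite fibers.}
Suppose that $m(u)=m(u')$. Then $\phi(u)$ and $\phi(u')$ are within $2D$ of each other, so $d(u,u')$ is bounded.

The chain defining $u$ ends with $\ba$. By \eqref{chain}, $\phi(u\ba^{-1})$ is within $D$ of an ancestor $y$ of $\phi(u)$. The distance from $y$ to $\phi(u)$ differs from $d(1,\ba)$ by at most $C+D$. Define $y'$ in the same way for $u'$. Then $y$ and $y'$ have boundedly different depths, and they are ancestors of vertices at bounded distance from each other. So the distance between $y$ and $y'$ is bounded, and hence so is $d(u\ba^{-1},u'\ba^{-1})$.

Thus $u^{-1}u'$ moves both $1$ and $\ba^{-1}$ by at most some $R$ that does not depend on $L$. We choose $L$ so that acylindricity applies to this $R$. Then every fiber of $m$ has at most $M$ elements.

\smallskip
\emph{Step 5: counting leaves.}
Let $T_N$ be the finite subtree spanned by the root and the vertices $v(u\ba)$, $v(u\bb\ba)$ with $u\in P_N$. By Steps 3 and 4, at least $\#P_N/M$ vertices of $T_N$ have two or more children. So $T_N$ has at least $\#P_N/M$ leaves.

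Each leaf equals $v(u)$ for some $u\in P_{N+c_2}$, where $c_2=|\ba|+|\bb|$. Choose one such $u$ for each leaf, and let $U$ be the set of chosen elements.

Suppose that $u_1\cdots u_k=u_1'\cdots u_k'$ with all factors in $U$. By \eqref{anc}, $v(u_1)$ and $v(u_1')$ are ancestors of the same vertex, so one is an ancestor of the other. Both are leaves of $T_N$, so they coincide, and $u_1=u_1'$. By induction all factors agree. Hence
$$(\#U)^k\le\beta\bigl(k(N+c_2)\bigr)\quad\text{for all }k.$$
Letting $k\to\infty$ gives $\#U\le\lambda^{N+c_2}$. Together with \eqref{large}, this yields $\beta(N)\le8M\lambda^{N+c_1+c_2}$.
\end{proof}

\subsection{Surfaces and orbifolds}
Let $S$ have $h\ge0$ holes, and let $g\ge1$ or $f\ge4$.

\begin{lemma}\label{holes}
The growth function of $\F(S)$ satisfies $\lambda^N\lesssim\gamma(N)\lesssim N^h\lambda^N$.
\end{lemma}

\begin{proof}
Let $G$ be the group of mapping classes of $S$ fixing the boundary, the punctures and the orbifold points pointwise. It acts on $\F(S)$ with finite stabilizers and finitely many orbits. The Dehn twists about the holes generate a central subgroup $Z\cong\Z^h$. The quotient $G/Z$ is the pure mapping class group of a surface of genus $g$ with $f$ punctures, which is acylindrically hyperbolic~\cite[Section~8]{O}. Applying Theorem~\ref{groups} to its action on $\F(S)/Z$, we see that the growth function of this graph satisfies $\bar\gamma(N)\asymp\bar\lambda^N$ for some $\bar\lambda$.

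The ball of radius $N$ in $\F(S)$ maps onto the ball of radius $N$ in $\F(S)/Z$. Suppose it contains both $x$ and $zx$, where $z\in Z$. Since $z$ is central and there are finitely many orbits, $z$ moves the base vertex by at most $2N+O(1)$. So $z$ has word length $O(N)$ in $G$.

By~\cite{FLM}, a subgroup generated by Dehn twists about disjoint, essential, pairwise non-isotopic curves is undistorted in the mapping class group. Applying this after gluing a one-holed torus to each hole, we see that $Z$ is undistorted in $G$. So there are $O(N^h)$ possible $z$.

Thus $\bar\gamma(N)\le\gamma(N)\lesssim N^h\bar\gamma(N)$. In particular $\lambda=\bar\lambda$, and the lemma follows.
\end{proof}

\subsection{Extended affine types}
Greenberg and Kaufman computed the cluster modular groups of all extended affine (doubly extended) types. These groups are virtually free~\cite[Section~6]{GK}. They grow exponentially by Theorem~\ref{known}, so they are non-elementary hyperbolic groups. Theorem~\ref{groups} then gives $\gamma(N)\asymp\lambda^N$ for the seven extended affine types in Theorem~\ref{known}(2). Together with Lemma~\ref{holes}, this proves Theorem~\ref{main}(3).

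\section{Growth for the torus with one hole}\label{torus}

Let $S_m$ be the torus with one hole carrying $m$ marked points. Its rank is $m+3$. Attaching a triangle to a boundary segment embeds $\F(S_m)$ in $\F(S_{m+1})$. Contracting one of the two new boundary segments, and collapsing the triangle on it, is a left inverse that does not increase distances. So the embedding is isometric. Its image is invariant under the mapping class group, and therefore lies within bounded distance of every vertex. Hence the $\asymp$-class of $\gamma$ does not depend on $m$, and we take $m=1$.

\subsection{The flip graph}
View $S_1$ as the real blow-up of $\R^2/\Z^2$ at the origin. Its boundary is the circle of directions $\R/2\pi\Z$, with marked point $0$.

Let $\theta\in\R$ have $\tan\theta\in\mathbb Q\cup\{\infty\}$. The straight arc of this slope meets the boundary at $\theta$ and $\theta+\pi$. Drag its ends to the marked point, following the segments of $\R$ from $\theta$ and $\theta+\pi$ to $0$. This gives an arc $\alpha_\theta$. Distinct $\theta$ give distinct arcs, because homology detects the slope and $\theta\mapsto\theta+2\pi$ is the boundary twist.

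For a Farey triangle $\Delta$, put $A(\Delta)=\{\theta:\tan\theta\in\Delta\}$. The arcs of four consecutive elements of $A(\Delta)$ form a triangulation. We denote it by $(\Delta,\theta)$, where $\theta$ is the least of the four. Its four flips are as follows:
\begin{itemize}
\item replace $\theta$ by one of its two neighbors in $A(\Delta)$;
\item replace $\Delta$ by one of the two adjacent Farey triangles containing $\tan\theta$.
\end{itemize}
Since $\F(S_1)$ is connected, this describes the whole graph.

Let $\bar\F$ be the quotient by $\theta\mapsto\theta+\pi$. Its vertices are the pairs $(\Delta,s)$ with $s\in\Delta$. The three vertices over $\Delta$ are pairwise adjacent. For adjacent $\Delta,\Delta'$, there is an edge from $(\Delta,s)$ to $(\Delta',s)$ for each $s\in\Delta\cap\Delta'$.

\subsection{The upper bound}
Root the dual tree of the Farey tessellation at the triangle $\Delta_0$ of the base vertex. Let $\rho(\Delta,s)$ be the distance from the base vertex in $\bar\F$. Call $\min_s\rho(\Delta,s)$ the \emph{height} of $\Delta$.

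Let $\Delta=\{l,r,s\}$ have parent $\Delta'\supset\{l,r\}$. Every path from the base vertex to a vertex over $\Delta$ uses one of the two edges between $\Delta'$ and $\Delta$. Moreover $|\rho(\Delta',l)-\rho(\Delta',r)|\le1$. Therefore
\begin{gather*}
\rho(\Delta,l)=\rho(\Delta',l)+1,\qquad \rho(\Delta,r)=\rho(\Delta',r)+1,\\
\rho(\Delta,s)=\min\bigl(\rho(\Delta,l),\rho(\Delta,r)\bigr)+1.
\end{gather*}
We say that $l$ \emph{leads} $\Delta$ if $\rho(\Delta,l)<\rho(\Delta,r)$, and that $\Delta$ is \emph{tied} if these two distances are equal.

If $l$ leads $\Delta$ and the height is $H$, then the distances at $l,r,s$ are $H,H+1,H+1$. The child $\Delta''$ of $\Delta$ across $\{r,s\}$ is tied, of height $H+2$. We call the following triangles the \emph{successors} of $\Delta$:
\begin{enumerate}
\item the other child of $\Delta$, which is led by $l$ and has height $H+1$;
\item the child of $\Delta''$ containing $s$, which is led by $s$ and has height $H+3$;
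\item the child of $\Delta''$ containing $r$, which is led by $r$ and has height $H+3$.
\end{enumerate}

Two children of $\Delta_0$ have leaders and height $1$. The third is tied, and its two children have leaders and height $3$. Every triangle with a leader arises from one of these four by a unique sequence of successors. So these triangles are counted by height by the series
$$\frac{2x+2x^3}{1-x-2x^3}.$$
Each tied triangle has a child with a leader, whose height is one greater. The only root of least modulus of $1-x-2x^3$ is $1/\lambda$, where $\lambda^3=\lambda^2+2$, and this root is simple. Hence $\bar\F$ has growth $\asymp\lambda^N$. A flip changes $\theta$ by less than $\pi$, so $\gamma(N)\lesssim N\lambda^N$.

\subsection{The lower bound}
Let $\Delta$ have leader $l$, height $H$ and parent $\Delta'$. Let $\Theta(\Delta)$ be the set of $\theta$ with $\tan\theta=l$ such that $(\Delta',\theta)$ is within $H-1$ flips of the base vertex of $\F(S_1)$. This set is finite, and it is nonempty because paths lift. For $\theta\in\Theta(\Delta)$, the vertex $(\Delta,\theta)$ is within $H$ flips of the base vertex.

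For the first successor, the corresponding set contains $\Theta(\Delta)$. For the second it contains a translate of $\Theta(\Delta)$: move to the neighboring angle of slope $s$ in $A(\Delta)$, and then cross to $\Delta''$.

For the third successor there are two routes of three flips from $(\Delta',\theta)$ to a vertex of slope $r$ over $\Delta''$. We can move to the neighboring angle of slope $r$ in $A(\Delta')$ and then cross twice. Or we can cross to $\Delta$, move to the neighboring angle of slope $r$ in $A(\Delta)$, and cross again. The third vertices of $\Delta$ and $\Delta'$ lie in different components of $\R P^1\setminus\{l,r\}$. So these two angles lie on opposite sides of $\theta$ and differ by $\pi$. The set for the third successor thus contains two different translates of $\Theta(\Delta)$, and it has more elements than $\Theta(\Delta)$.

Now start from a fixed triangle of height $1$ with a leader. A sequence of successors that raises the height by $N$ and uses the third successor $j$ times gives more than $j$ vertices within $N+1$ flips of the base vertex. Different sequences end at different triangles. The sum of $j$ over all such sequences is the coefficient of $x^N$ in
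$$\frac{x^3}{(1-x-2x^3)^2},$$
which is $\asymp N\lambda^N$. So $\gamma(N)\gtrsim N\lambda^N$, and Theorem~\ref{main}(4) is proved.

\section{Coefficients}\label{coeff}

The argument of Section~\ref{infinite} uses only the exchange matrices and the $n$-regularity of the exchange graph, so it applies with any coefficients. In the other parts of Theorem~\ref{main} the matrix is skew-symmetrizable. In that case the exchange graph does not depend on the coefficients, and a seed is determined by its cluster~\cite{CL}. Hence Theorem~\ref{main} holds for arbitrary coefficients. For skew-symmetrizable algebras, $\gamma(N)$ equally counts clusters, as in~\cite{FSTT}.

\end{document}
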